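\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{examples}[definition]{Examples}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newenvironment{abc}{\begin{enumerate}\renewcommand{\theenumi}{\alph{enumi}}\renewcommand{\labelenumi}{\theenumi)}}{\end{enumerate}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gof}{\mathfrak{f}}
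\newcommand{\gog}{\mathfrak{g}}
\newcommand{\hoh}{\mathfrak{h}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Weyl}{\mathrm{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf The Helffer--Nourrigat conjecture for pseudodifferential operators and singular foliations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove the Helffer--Nourrigat criterion of maximal hypoellipticity for \emph{any} system of polynomials in first order pseudodifferential operators with imaginary principal symbols. For vector fields satisfying H\"ormander's condition, the criterion is due to Androulidakis, Mohsen and Yuncken and, microlocally, to Mohsen; first order systems were treated by Nourrigat. For the $L^2$ estimate we do not need H\"ormander's condition. It is enough that the Poisson brackets of the symbols span a finitely generated module, as in a singular foliation. This is always the case for real analytic symbols.

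\noindent The main step compares the convolution operators of such a foliation with representations of a nilpotent group. Along a single wave packet these operators look like an induced representation, and amenability turns this local information into a bound on their norm.
\end{abstract}

\section*{Introduction}

Many operators of analysis are polynomials in vector fields $X_1,\dots,X_p$ which do not span the tangent space. Sums of squares, Kolmogorov operators and the Kohn Laplacian are of this kind. The basic question about such an operator $P$, of degree $m$, is whether $Pf$ controls all the derivatives $X_{i_1}\cdots X_{i_m}f$ in $L^2$.

If the module spanned by the $X_j$ is closed under brackets, it is a singular foliation. Androulidakis and Skandalis \cite{AS1} attached to it a holonomy groupoid and a $C^*$-algebra. Their purpose was to study these operators through a symbol defined on the cotangent space of the foliation, and they built the corresponding calculus in \cite{AS2}.

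If instead the brackets span the tangent space, the right models are nilpotent groups \cite{RS,HN1}. Helffer and Nourrigat \cite{HN2} conjectured that $P$ is \emph{maximally hypoelliptic}, meaning that the answer to the question is positive, if and only if $P$ is injective in the non-trivial representations belonging to an explicit cone. Using the $C^*$-algebra of \cite{AS1} and its blow-up \cite{Mohsen1}, Androulidakis, Mohsen and Yuncken \cite{AMY} proved this conjecture, and Mohsen \cite{Mohsen2} has recently proved its microlocal form. See \cite{Debord} for a survey. In both theorems the $X_j$ have to be:
\begin{enumerate}
\item \emph{vector fields}, so that the operators act along a groupoid over the manifold;
\item \emph{bracket generating}.
\end{enumerate}

The first requirement is the serious one. The problem and the conjectured answer are invariant under canonical transformations, while the class of vector fields is not. Their natural setting is that of pseudodifferential $X_j$. There the case $P=X_1+iX_2$ is already the subject of the subellipticity theorem of Egorov and H\"ormander (\cite{Egorov}, \cite[Chap.~27]{Hormander}). Nourrigat developed a microlocal reduction which gives the necessity of the condition \cite{N1}, and he proved its sufficiency for first order systems \cite{N3}. To our knowledge, sufficiency for polynomials of arbitrary degree, with brackets of arbitrary length, has remained open.

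This paper removes the first requirement, and replaces the second by the condition which defines a singular foliation.

Let $X_1,\dots,X_p$ be classical pseudodifferential operators of order $1$ on a closed manifold $M$, with principal symbols $ia_j$, where $a_j$ is real. Give $X_j$ an integer weight $w_j\ge1$. For a word $\alpha=(\alpha_1,\dots,\alpha_k)$ put $X^\alpha=X_{\alpha_1}\cdots X_{\alpha_k}$ and $|\alpha|=\sum w_{\alpha_i}$. Let $\gof$ be the free Lie algebra on generators $Y_j$ of weight $w_j$. The assignment $Y_j\mapsto a_j$ extends to a morphism $Y\mapsto a_Y$ for the Poisson bracket.

We say that the $X_j$ \emph{generate a foliation at} $\omega\in S^*M$ if the germs at $\omega$ of the $a_Y$ span a finitely generated module over the smooth functions homogeneous of degree $0$. Choose then $r\ge\max w_j$ such that the $Y$ of weight $\le r$ give generators. Put $\gog=\gof/\gof_{>r}$, let $G$ be the corresponding simply connected group, and let $\pi_\ell$ be the irreducible representation attached to $\ell\in\gog^*$. The \emph{Helffer--Nourrigat cone} $\Gamma_\omega$ is the set of $\ell\in\gog^*$ of the form
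$$\ell(Y)=\lim_\nu\, t_\nu^{w}\,a_Y(x_\nu,\xi_\nu)\qquad(Y\text{ homogeneous of weight }w\le r),$$
where $t_\nu\to0^+$, $|\xi_\nu|\to\infty$ and the ray through $(x_\nu,\xi_\nu)$ tends to $\omega$.

\begin{theorem}\label{main}
Assume that the $X_j$ generate a foliation at $\omega$, and let $m\ge1$ be a common multiple of their weights. Let $P=\sum_{|\alpha|\le m}A_\alpha X^\alpha$, where the $A_\alpha$ are $q'\times q$ matrices of classical pseudodifferential operators of order $0$. Put $P_\omega=\sum_{|\alpha|=m}\sigma(A_\alpha)(\omega)Y^\alpha$. The following are equivalent:
\begin{itemize}
\item[a)] For every $\ell\in\Gamma_\omega\setminus\{0\}$, the operator $\pi_\ell(P_\omega)$ is injective on smooth vectors.
\item[b)] There are a scalar operator $A$ of order $0$, elliptic at $\omega$, and a constant $C$ such that for all smooth $f$
$$\sum_{|\alpha|=m}\|AX^\alpha f\|\le C\Big(\|Pf\|+\sum_{|\alpha|<m}\|X^\alpha f\|\Big).$$
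\end{itemize}
If some $a_Y$ does not vanish at $\omega$ (H\"ormander's condition), they imply that $P$ is microlocally hypoelliptic at $\omega$, and they are also equivalent to:
\begin{itemize}
\item[c)] For every $s\in\R$ and every distribution $f$, if $Pf$ is in $H^s$ at $\omega$, then so is $X^\alpha f$ for $|\alpha|\le m$.
\end{itemize}
\end{theorem}

The global form of this result is corollary \ref{global}.

Our starting point is the construction of \cite[prop.~2.10]{AS1}: exponentiate the generators of the foliation, and integrate against a function of the parameters. With a scale parameter $t$, as in the tangent groupoid of \cite[\S6]{AS1} and in \cite{DS,AMY}, this gives operators $\Op_t(k)$ for $k\in C_c^\infty(G)$. They multiply asymptotically as in the convolution algebra of $G$. Here the exponentials are Fourier integral operators, so there is no groupoid over $M$ from which to read the norm of $\Op_t(k)$. We proceed in three steps.
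\begin{itemize}
\item Pairing the translates of a function with one wave packet gives a function on $G$. In the limit it is equivariant under the directions $\hoh\subset\gog$ whose symbols are stationary on the packet. It is thus a section for a representation induced from a character $e^{i\ell}$. The other directions can be varied freely within the packet, so the whole affine space $\ell+\hoh^\perp$ lies in $\Gamma_\omega$. This space describes the spectrum of the induced representation. We obtain an upper bound for the norm (theorem \ref{upper}), with no normal form for the symbols. This is the main new point.
\item Conversely, superposing wave packets along a leaf realizes every point of the cone.
\item Injectivity allows one to divide by $P_\omega$ on the group, up to an error which is small on the cone. Summing over dyadic scales gives a left parametrix.
\end{itemize}
We use the classical pseudodifferential calculus, the orbit method and elementary $C^*$-algebra theory. The results of \cite{AMY,Mohsen2,N1,N3} are not used.

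\bigskip
The sections are arranged in the following way:
\begin{itemize}
\item Section 1 fixes the notation and collects facts on nilpotent groups.
\item Section 2 introduces the convolution operators.
\item Section 3 bounds their norm by means of the cone.
\item Section 4 realizes the points of the cone and proves that b) implies a).
\item Section 5 constructs the parametrix and completes the proof.
\item Section 6 gives the global statement and two illustrations.
\end{itemize}

\section{Preliminaries}

\subsection{Pseudodifferential foliations}

Fix a smooth positive density on $M$, put $n=\dim M$ and fix $\omega\in S^*M$. Inner products are linear in the first variable. We write $\Psi^k$ for the scalar classical operators of order $k$, and we say that $A\in\Psi^0$ \emph{equals $1$ near} $\omega$ if $\omega\notin\WF(1-A)$. If $X,X'\in\Psi^1$ have symbols $ia,ia'$, then $[X,X']$ has symbol $i\{a,a'\}$. We put $H_a=\{a,\cdot\}$.

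A \emph{lower order term} is a combination of the $X^\beta$, $|\beta|<m$, with coefficients in $\Psi^0$. Since $[X_j,\Psi^0]$ and $\Psi^{-1}X_j$ lie in $\Psi^0$, the commutator of $P$ with an element of $\Psi^0$ is a lower order term.

\begin{examples}\label{exa}
The $X_j$ generate a foliation at $\omega$ in each of the following cases.
\begin{enumerate}
\item H\"ormander's condition holds at $\omega$.
\item The $a_j$ are real analytic near $\omega$. Indeed, the ring of analytic germs is noetherian.
\item The $X_j$ are vector fields which, together with their iterated brackets, span a singular foliation in the sense of \cite{AS1}.
\end{enumerate}
\end{examples}

Identify $\gog$ with the part of $\gof$ of weight $\le r$. Complete $Y_1,\dots,Y_p$ to a homogeneous basis $Y_1,\dots,Y_d$, with weights $w_1,\dots,w_d$, and declare it orthonormal. We make two changes, which do not affect conditions a), b), c).

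First, we replace each $X_j$ by its skew-adjoint part. This modifies $X^\alpha$ by terms of smaller weight. For $p<i\le d$, let $X_i$ be the combination of commutators which corresponds to $Y_i$.

Secondly, we replace each $X_i$, $i\le d$, by $A_0X_iA_0^*$. Here $A_0\in\Psi^0$ equals $1$ near $\omega$, and $\WF(A_0)$ lies in an open cone where the $a_Y$ of weight $\le2r$ are combinations of the $a_{Y_i}$. Nothing changes microlocally near $\omega$. (To see that b) is unaffected, apply it to $A_1f$, where $A_1$ equals $1$ near $\omega$ and has a small wave front set.) The symbol of $X_i$ is now $i\chi a_{Y_i}$, with $\chi=|\sigma(A_0)|^2$. From now on words may use all $d$ letters, except in $P$, in its lower order terms and in conditions b), c).

We identify $G$ with $\gog$ by the exponential map. For $g=\sum g_iY_i$ put
$$X_{t,i}=t^{w_i}X_i,\qquad X_t(g)=\sum g_iX_{t,i},$$
and let $X_t^\alpha=t^{|\alpha|}X^\alpha$. The symbol of $X_t(g)$ is $ia_{t,g}=i\langle a_t,g\rangle$, which defines a map $a_t:T^*M\setminus0\to\gog^*$. We have
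$$\{\chi a,\chi a'\}=\chi^2\{a,a'\}+\{a,\chi\}\chi a'+\{\chi,a'\}\chi a.$$
It follows that, on the whole of $T^*M\setminus0$,
\begin{equation}\label{bracket}
\{a_{t,Y},a_{t,Y'}\}(z)=\langle a_t(z),\gamma(t,z)(Y,Y')\rangle,\qquad\gamma(0,z)(Y,Y')=\chi(z)[Y,Y'].
\end{equation}
Here $\gamma(t,z):\gog\times\gog\to\gog$ is bilinear, polynomial in $t$, and smooth and homogeneous of degree $0$ in $z$.

\subsection{Concentrated sequences}

\begin{definition}
A sequence $(v_\nu)$ of smooth functions, bounded in $L^2(M)$, is \emph{concentrated} if $\|Av_\nu\|\to0$ for every $A\in\Psi^0$ with $\sigma(A)(\omega)=0$.
\end{definition}

Such a sequence tends weakly to $0$. It will always come with a sequence $t=t_\nu\to0^+$, and we often omit the index $\nu$. We write $v\equiv v'$ if $\|v_\nu-v'_\nu\|\to0$.

There are operators $B_\nu\in\Psi^0$, equal to $1$ near $\omega$, whose wave front sets shrink to $\omega$, and such that
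\begin{equation}\label{Bnu}
\|B_\nu\|\le2,\qquad\|AB_\nu\|\to0\quad\text{for all }A\in\Psi^0\text{ with }\sigma(A)(\omega)=0.
\end{equation}
To get them, take shrinking cut-offs with symbols in $[0,1]$ and multiply them on the right by $1-\Pi_\nu$, where the $\Pi_\nu$ are finite rank smoothing projections increasing fast enough to $1$. Then \eqref{Bnu} holds because the essential norm is the supremum of the symbol and $\Psi^0$ is norm separable. If $(f_\nu)$ is smooth and bounded in $L^2$, then $(B_\nu f_\nu)$ is concentrated.

\subsection{Nilpotent groups}

Let $R_Y$ be the right invariant vector field of $Y\in\gog$, and put $R_i=R_{Y_i}$. For $k\in C_c^\infty(G)$, we denote by $g*k$ the left translate of $k$ by $g$; when $Y$ is regarded as an element of the enveloping algebra, $Y*k=-R_Yk$. Let $k_t$ be the image of the measure $k(g)\,dg$ under the dilation $\delta_t:Y_i\mapsto t^{w_i}Y_i$, and put $k^{(i)}=k_{2^{-i}}$. The transpose of $\delta_t$ is also denoted by $\delta_t$.

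For $\Gamma\subset\gog^*$ put $\|k\|_\Gamma=\sup_{\ell\in\Gamma}\|\pi_\ell(k)\|$. For a matrix, we take the sum of the norms of the entries. A \emph{cone} in $\gog^*$ is a non-empty closed subset invariant under dilations and under the coadjoint action. We will use the following facts.

\begin{enumerate}
\item[(N1)] The map $\ell\mapsto\pi_\ell$ induces a homeomorphism $\gog^*/G\to\widehat G$ \cite{Kirillov,Brown}. Hence, if $\Gamma$ is closed and coadjoint invariant, the irreducible representations of the Hausdorff completion $C^*_\Gamma$ of $C_c^\infty(G)$ for $\|\ \|_\Gamma$ are the $\pi_\ell$, $\ell\in\Gamma$. If such sets $\Gamma_s$ decrease to $\Gamma$, then $\|k\|_{\Gamma_s}\to\|k\|_\Gamma$, since the union of the corresponding ideals is dense in the ideal of $\Gamma$.

\item[(N2)] Let $\hoh$ be a subalgebra with $\ell([\hoh,\hoh])=0$. The representation $\Ind_{\hoh,\ell}$ induced from the character $e^{i\ell}$ of $\exp\hoh$ is quasi-equivalent to the direct integral of the $\pi_{\ell'}$ over $\ell'\in\ell+\hoh^\perp$, for Lebesgue measure \cite{CGG}. By lower semi-continuity of the norm, $\|\Ind_{\hoh,\ell}(k)\|=\|k\|_{\ell+\hoh^\perp}$.

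\item[(N3)] Let $\ell\ne0$, and let $\gog_j$ be the component of largest weight on which $\ell$ does not vanish. Then $\ell|_{\gog_j}$ is constant on the orbit of $\ell$, and $\pi_\ell(Y)=i\ell(Y)$ for $Y\in\gog_j$. Convolving $k_t$ with powers of such a $Y$ shows that $\|\pi_\ell(k_t)\|$ decreases rapidly as $t\to\infty$.

\item[(N4)] A \emph{distribution vector} of $\pi$ is a continuous antilinear form on the smooth vectors. It is a finite sum $\sum\pi(Y^\beta)v_\beta$, with the $v_\beta$ in the Hilbert space.
\end{enumerate}

Let $\cD_J\subset C_c^\infty(G)$ consist of the functions orthogonal to all polynomials of weight $<2rJ$. These include the polynomials of degree $<2J$. The space $\cD_J$ is a two-sided $*$-ideal, stable under dilations and invariant derivatives. By Taylor's formula, for $k,k'\in\cD_J$,
\begin{equation}\label{groupao}
\|k^{(i)}*k'^{(j)}\|_{L^1}\le C\,2^{-J|i-j|}.
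\end{equation}
The use of kernels with vanishing moments follows \cite{CGGP,DS}.

\section{Convolution operators}

\subsection{Exponentials near the identity}

The next statement is the Hamiltonian counterpart of \cite[props.~1.6 and 2.10]{AS1}.

\begin{proposition}\label{flow}
\begin{abc}
\item There is a smooth function $\mu_s(t,g,z)\in\operatorname{End}(\gog)$, homogeneous of degree $0$ in $z$, such that
$$a_t\big(\exp(sH_{a_{t,g}})z\big)=a_t(z)\circ\mu_s(t,g,z),\qquad\mu_s(0,g,z)=e^{s\chi(z)\ad g}.$$
\item Put $h=\int_0^1\mu_s\,ds$. For $g$ in a compact set and $t$ small, $h(t,g,z)$ is invertible for all $z$. In exponential coordinates, $R_Y(g)=h(0,g,\omega)^{-1}Y$.
\item The set $\Gamma_\omega$ is a cone.
\end{abc}
\end{proposition}

\begin{proof}
\begin{abc}
\item Along the trajectory $z_s$, solve $\dot\mu_s=\mu_s\circ\gamma(t,z_s)(g,\cdot)$ with $\mu_0=1$, and use \eqref{bracket}. For $t=0$ the trajectory is constant.
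\item For $t=0$ the matrix $h$ is unipotent. At $\omega$ it equals $(e^{\ad g}-1)/\ad g$, the right logarithmic derivative of the exponential map.
\item Closedness follows by a diagonal argument, and invariance under dilations is clear. If $a_{t_\nu}(z_\nu)\to\ell$, the points $\exp(H_{a_{t_\nu,g}})z_\nu$ give the limit $\ell\circ e^{\ad g}$, by (a).\qedhere
\end{abc}
\end{proof}

The operator $X_t(g)$ is essentially skew-adjoint, and the unitary $U_t(g)=\exp X_t(g)$ preserves $C^\infty(M)$. We use Egorov's theorem with parameters: if $A\in\Psi^k$, then $U_t(g)AU_t(g)^{-1}$ is a smooth family in $\Psi^k$, with symbol $\sigma(A)\circ\exp H_{a_{t,g}}$. Note also that
\begin{equation}\label{commute}
\|[A,U_t(g)]\|\le\|[A,X_t(g)]\|\le C_A\,t\,|g|\qquad(A\in\Psi^0,\ t\le1).
\end{equation}

\subsection{The operators and their symbols}

\begin{definition}
\begin{abc}
\item For $k\in C_c^\infty(G)$ put $\Op_t(k)=\int k(g)U_t(g)\,dg$.
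\item Let $\cA$ be the space of families $T_t=\int b(t,g)U_t(g)\,dg$, defined for small $t>0$, where $b:[0,t_0]\times G\to\Psi^0$ is smooth and compactly supported. We say that $T$ \emph{has symbol} $k(g)=\sigma(b(0,g))(\omega)$.
\item A \emph{$t$-polynomial} is a finite sum of terms $t^jAX_t^\alpha$, with $j\in\N$ and $A\in\Psi^0$.
\end{abc}
\end{definition}

The symbol depends on the amplitude $b$; we never need it to be determined by $T$. Clearly $\|\Op_t(k)\|\le\|k\|_{L^1}$ and $\Op_s(k_t)=\Op_{st}(k)$. The $t$-polynomials form a $*$-algebra.

\begin{lemma}\label{integrate}
Let $v_\nu:C_c^\infty(G)\to C^\infty(M)$ be continuous linear maps. Assume that $\|X_{t,i}v_\nu(\theta)-v_\nu(Y_i*\theta)\|$ tends to $0$ for all $i,\theta$, and is uniformly bounded for $\theta$ in a bounded set and $\nu$ large. Then
$$U_t(g)v(\theta)\equiv v(g*\theta)\qquad\text{and}\qquad\Op_t(k)v(\theta)\equiv v(k*\theta).$$
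\end{lemma}

\begin{proof}
The derivative in $s\in[0,1]$ of $U_t(-sg)\,v_\nu\big((sg)*\theta\big)$ tends to $0$ boundedly. Integrate in $s$, and then against $k(g)\,dg$.
\end{proof}

\begin{proposition}\label{calculus}
Let $T\in\cA$ have symbol $k$, and let $A\in\Psi^0$.
\begin{abc}
\item The families $T_t^*$, $AT_t$ and $X_{t,i}T_t$ belong to $\cA$, with symbols $k^*$, $\sigma(A)(\omega)k$ and $Y_i*k$. By taking adjoints, the same holds on the right. In particular, each $X_t^\alpha T_tX_t^\beta$ is uniformly bounded on an interval $(0,t_0]$ which does not depend on $\alpha,\beta$.
\item If $v$ is concentrated, then $T_tv$ is concentrated and $T_tv\equiv\Op_t(k)v$.
\item If $v$ is concentrated, then $U_t(g)\Op_t(k)v\equiv\Op_t(g*k)v$ and $\Op_t(k')\Op_t(k)v\equiv\Op_t(k'*k)v$.
\end{abc}
\end{proposition}

\begin{proof}
\begin{abc}
\item The adjoint has amplitude $U_t(g)b(t,-g)^*U_t(g)^{-1}$, and the case of $AT_t$ is clear. By Duhamel's formula, $\partial_{g_j}U_t(g)=Q_jU_t(g)$, where
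$$Q_j=\int_0^1U_t(sg)X_{t,j}U_t(-sg)\,ds.$$
This is $t$ times a smooth family in $\Psi^1$, and its symbol is $i\langle a_t,hY_j\rangle$. Quantizing the entries of $h^{-1}$, we find smooth families $C_{ij},C_i$ in $\Psi^0$ such that $X_{t,i}=\sum_jC_{ij}Q_j+tC_i$ near the support of $b$, for $t$ small. After an integration by parts, $X_{t,i}T_t$ has amplitude
$$[X_{t,i},b]+t\,bC_i-\sum_j\partial_{g_j}(bC_{ij}).$$
Since $R_i$ has no divergence, the symbol is $-R_ik$ by proposition \ref{flow}.b).
\item By \eqref{commute}, $U_t(g)v$ is concentrated. Hence $b(t,g)U_t(g)v\equiv k(g)U_t(g)v$ for each $g$. Conclude by dominated convergence.
\item By (a) and (b), lemma \ref{integrate} applies to $\theta\mapsto\Op_t(\theta)v$.\qedhere
\end{abc}
\end{proof}

\subsection{Comparison of scales}

Fix $J$. A family is \emph{oscillating} if it is a finite sum of terms $D_t\Op_t(k)D'_t$, where $k\in\cD_J$ and $D,D'$ are $t$-polynomials. Oscillating families belong to $\cA$, and their adjoints are oscillating.

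\begin{lemma}\label{ao}
Let $T$ be oscillating. There are $C,N$ such that, for $s\le t$ small and $v$ smooth,
$$\|T_sv\|\le C(s/t)^J\max_{|\alpha|\le N}\|X_t^\alpha v\|.$$
Hence $\|T_sT'_t\|+\|T'_tT_s\|\le C(s/t)^J$ for $T'\in\cA$ and $s\le t$.
\end{lemma}

\begin{proof}
We may assume that $T_s=D_s\Op_s(k)D'_s$. Put $v'=D'_sv$. Each $\|X_t^\alpha v'\|$ is bounded by finitely many $\|X_t^\beta v\|$, uniformly for $s\le t$. The Taylor polynomial $\sum_{j<2J}X_s(g)^jv'/j!$ of $U_s(g)v'$ has integral zero against $k$, and the remainder has norm at most $\|X_s(g)^{2J}v'\|$. This bounds $\|\Op_s(k)v'\|$ as required, with exponent $2J$. Finally
$$\|D_s\Op_s(k)v'\|^2\le\|D_s^*D_s\Op_s(k)\|\,\|v'\|\,\|\Op_s(k)v'\|.$$
The last assertion follows from proposition \ref{calculus}.a), and by taking adjoints.
\end{proof}

\section{The cone bounds the norm}

\subsection{Wave packets}

Let $\varphi(y)=\pi^{-n/4}e^{-|y|^2/2}$ on $\R^n$. For $Z=(y_0,\eta_0)\in\R^{2n}$ put $(\tau_Z\rho)(y)=e^{i\eta_0\cdot(y-y_0)}\rho(y-y_0)$. We write $b^\Weyl$ for the Weyl quantization of $b$, and $T_Zb$ for the affine function tangent to $b$ at $Z$. Two elementary facts will be used. For $\rho,\rho'\in\cS(\R^n)$,
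\begin{equation}\label{overlap}
|\langle\tau_Z\rho,\tau_{Z'}\rho'\rangle|\le C_N(1+|Z-Z'|)^{-N},
\end{equation}
where $C_N$ is a product of Schwartz seminorms of $\rho$ and $\rho'$. If the derivatives of $b$ of order $\ge2$ are bounded, then
\begin{equation}\label{taylor}
b^\Weyl\tau_Z\varphi=(T_Zb)^\Weyl\tau_Z\varphi+\tau_Z\rho,
\end{equation}
where each Schwartz seminorm of $\rho$ is bounded by finitely many sup norms of these derivatives, uniformly in $Z$.

Near the base point $x_0$ of $\omega$, choose coordinates in which the density is Lebesgue measure. Let $\cZ$ be the set of triples $z=(j,x,\xi)$, where $j\in\N$, $x$ lies in a small ball around $x_0$, and $2^{j-2}\le|\xi|\le2^{j+2}$. We give each layer the measure $(2\pi)^{-n}dx\,d\xi$. For a symbol $a$ put
$$\nabla a(z)=(2^{-j/2}\partial_xa,\;2^{j/2}\partial_\xi a)(x,\xi)\in\R^{2n}.$$
A \emph{neighborhood of $\omega$ in $\cZ$} is the set of $z$ with $j\ge j_0$ and $(x,\xi)$ in a given conic neighborhood of $\omega$. The following is a standard property of the wave packet transform (compare \cite{CF,Tataru}).

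\begin{lemma}\label{packets}
There are bounded operators $\cW_0,\dots,\cW_{2n}:L^2(M)\to L^2(\cZ)$, with $\|\cW_0\|\le1$, such that:
\begin{abc}
\item If $X\in\Psi^1$ has symbol $ia$, with $a$ real, then $\cW_0X-ia\cW_0-i\sum_{c=1}^{2n}(\nabla_ca)\cW_c$ is bounded.
\item If $v$ is concentrated and $\cZ'$ is a neighborhood of $\omega$, then $\|\cW_0v_\nu\|_{L^2(\cZ')}-\|v_\nu\|\to0$.
\end{abc}
\end{lemma}

\begin{proof}
Let $0\le\chi_0\le1$ be supported in the chart and equal to $1$ on the ball. Take a dyadic partition $p_j(\xi)=p_0(2^{-j}\xi)$, with $p_0$ supported in $1/2\le|\xi|\le2$ and $\sum p_j^2\le1$, with equality for $|\xi|\ge1$. For $\rho\in\cS$ put $\rho_z(x')=2^{jn/4}e^{i\xi\cdot(x'-x)}\rho(2^{j/2}(x'-x))$. Define
$$\cW_0v(z)=\langle p_j(D)\chi_0v,\varphi_z\rangle.$$
Define $\cW_1,\dots,\cW_{2n}$ in the same way, with $\varphi$ replaced by the functions $y_c\varphi$ and $-i\partial_{y_c}\varphi$. The Gaussian transform over all $(x,\xi)$ is an isometry, so $\|\cW_0\|\le1$. By \eqref{overlap} and Schur's test, the transform remains bounded if $\varphi$ is replaced by a profile which depends on $z$ and stays bounded in $\cS$.
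\begin{abc}
\item Let $a^j$ be the product of $a$ with fixed cut-offs in $x$ and in $2^{-j}\xi$, equal to $1$ near the support of $\chi_0$ and for $1/8\le2^{-j}|\xi|\le8$. The family $\big(p_j(D)\chi_0X-i(a^j)^\Weyl p_j(D)\chi_0\big)_j$ is an $\ell^2$-valued operator of order $0$, hence bounded. In the variables $(2^{j/2}x,2^{-j/2}\xi)$, the derivatives of $a^j$ of order $\ge2$ are bounded uniformly in $j$. Apply \eqref{taylor}.
\item We have $v\equiv Av$, where $A$ equals $1$ near $\omega$ and $\WF(A)$ is as small as we wish. The part outside $\cZ'$ of the full transform of $Af$ is a compact operator of $f$, by non-stationary phase. Since $v_\nu\to0$ weakly, the claim follows.\qedhere
\end{abc}
\end{proof}

\subsection{The norm estimate}

\begin{theorem}\label{upper}
Let $k\in C_c^\infty(G)$, $t_\nu\to0^+$, and let $v$ be concentrated, with $\|v_\nu\|\le1$. Then
$$\limsup_\nu\|\Op_{t_\nu}(k)v_\nu\|\le\|k\|_{\Gamma_\omega}.$$
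\end{theorem}

\begin{proof}
Let $\kappa>0$ be smaller than the left hand side. Choose $\theta\in C_c^\infty(G)$, non-negative with integral $1$, such that $k*\theta$ is close to $k$ in $L^1$. Passing to a subsequence, we may assume that $\|\Op_t(k*\theta)v\|\to\kappa_1>\kappa$.

Fix $\eps>0$. Let $\beta(g)=c\,e^{-\eps'\operatorname{dist}(1,g)}$, for a left invariant Riemannian distance. We take $\eps'>0$ so small that $\beta(gu)/\beta(g)$ and its inverse are within $\eps$ of $1$ for $u\in\operatorname{supp}k$. Since $G$ has polynomial growth, we can normalize $\int\beta^2=1$. Choose a compact set $\Omega$ with $\kappa_1^2\int_\Omega\beta^2>\kappa^2$. For a function $F$ on $G$ put $(\lambda(k)F)(g)=\int k(u)F(gu)\,du$. Then
\begin{equation}\label{crude}
\|\beta\,\lambda(k)F\|\le(1+\eps)\|k\|_{L^1}\|\beta F\|.
\end{equation}

\emph{1. Functions on the group.} For $z\in\cZ$ and $0\le c\le2n$ put
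$$F^c_z(g)=\big(\cW_c\Op_t(g*\theta)v\big)(z),\qquad F_z=F_z^0.$$
The functions $R_iF_z$ and $\lambda(k)F_z$ are obtained from $F_z$ by replacing $g*\theta$ with $Y_i*g*\theta$ and $g*k*\theta$ respectively. Put
\begin{equation}\label{error}
e_{z,i}=R_iF_z-ia_{t,Y_i}(z)F_z-i\sum_{c\ge1}\nabla_ca_{t,Y_i}(z)F^c_z.
\end{equation}
By proposition \ref{calculus} and lemma \ref{packets}.a), whose remainder is multiplied here by $t^{w_i}$, the $e_{z,i}$ tend to $0$ in $L^2(\cZ\times\Omega')$ for each compact $\Omega'$. Let compact sets $\Omega_\nu$ exhaust $G$ slowly, and define
\begin{align*}
N(z)&=\|\beta F_z\|^2,&I(z)&=\|\beta\,\lambda(k)F_z\|^2_{L^2(\Omega)},\\
S(z)&=\sum_i\|\beta R_iF_z\|^2+\sum_c\|\beta F^c_z\|^2,&E(z)&=\sum_i\|e_{z,i}\|^2_{L^2(\Omega_\nu)}.
\end{align*}
Then $\int N\le1$, and $\int E\le\eps_\nu^2$ for a positive sequence $\eps_\nu\to0$. The integral $\int S$ is bounded, because $\|Y_i*g*\theta\|_{L^1}$ grows polynomially in $g$. By proposition \ref{calculus}.c), $\|\Op_t(g*k*\theta)v\|\to\kappa_1$ for every $g$. So, by lemma \ref{packets}.b), there are neighborhoods $\cZ_\nu$ shrinking slowly to $\omega$ such that $\int_{\cZ_\nu}I\to\kappa_1^2\int_\Omega\beta^2$.

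\emph{2. Choice of one wave packet.} For a small fixed $\eta>0$ and all large $\nu$, the function $I-\kappa^2N-\eta S-E/\eps_\nu$ has a positive integral over $\cZ_\nu$. Choose a point $z_\nu\in\cZ_\nu$ where it is positive. By \eqref{crude}, $I\le CN$. Hence $N(z_\nu)>0$, and we divide all the $F^c_{z_\nu}$ by $N(z_\nu)^{1/2}$. Call the resulting functions $F^c_\nu$. After this normalization
$$N=1,\qquad I>\kappa^2,\qquad S\le C/\eta,\qquad E\to0.$$
By Rellich's theorem, a subsequence of $F_\nu=F^0_\nu$ converges in $L^2_{\rm loc}(G)$ to a function $F$, and
\begin{equation}\label{limitF}
\|\beta F\|\le1,\qquad\|\beta\,\lambda(k)F\|\ge\kappa.
\end{equation}
In particular $F\ne0$.

\emph{3. An affine subspace of the cone.} Let $L_\nu:\gog\to\R^{2n}$ be the map $Y\mapsto\nabla a_{t,Y}(z_\nu)$. Take the inner product of \eqref{error} with $F_\nu$ over a compact set on which $F$ has non-zero norm, and keep the imaginary part. We find that
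$$\ell_\nu=a_t(z_\nu)+L_\nu^*\zeta_\nu,\qquad\text{where}\quad\zeta_{\nu,c}=\operatorname{Re}\langle F^c_\nu,F_\nu\rangle/\langle F_\nu,F_\nu\rangle,$$
is bounded in $\gog^*$. The vectors $\zeta_\nu$ are bounded too. We may assume that $\ell_\nu\to\ell$, that an orthonormal eigenbasis of $L_\nu^*L_\nu$ converges, and that the eigenvalues converge in $[0,\infty]$. Let $\hoh$ be spanned by the limits of those eigenvectors whose eigenvalue tends to $0$.

The other eigenvalues stay away from $0$. So every element of $\ell+\hoh^\perp$ is a limit of $a_t(z_\nu)+L_\nu^*\zeta'_\nu$, with $\zeta'_\nu=(y_\nu,\eta_\nu)$ bounded. Write $z_\nu=(j,x,\xi)$. By Taylor's formula this expression equals
$$a_t(x+2^{-j/2}y_\nu,\;\xi+2^{j/2}\eta_\nu)+O(t).$$
Since the $\cZ_\nu$ shrink to $\omega$, we conclude that
\begin{equation}\label{affine}
\ell+\hoh^\perp\subset\Gamma_\omega.
\end{equation}

\emph{4. An induced representation.} Let $Y\in\hoh$, and choose $Y^{(\nu)}\to Y$ with $L_\nu Y^{(\nu)}\to0$. Then $\langle a_t(z_\nu),Y^{(\nu)}\rangle\to\ell(Y)$. Combining the equations \eqref{error} with the coordinates of $Y^{(\nu)}$ and passing to the limit, we get $R_YF=i\ell(Y)F$ in the sense of distributions.

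Let $\hoh_1$ be the space of all $Y$ for which $R_YF=i\ell_1(Y)F$ with some real number $\ell_1(Y)$. It is a subalgebra containing $\hoh$, and $\ell_1$ vanishes on $[\hoh_1,\hoh_1]$. Extend $\ell_1$ to $\gog$. Then $\ell_1+\hoh_1^\perp\subset\ell+\hoh^\perp$. With $H_1=\exp\hoh_1$, we have $F(ug)=e^{i\ell_1(u)}F(g)$ for $u\in H_1$.

On the functions with this equivariance which are square integrable over $H_1\backslash G$, the operator $\lambda(k)$ is $\Ind_{\hoh_1,\ell_1}(k)$. By (N2) and \eqref{affine}, its norm is at most $\|k\|_{\Gamma_\omega}$.

Put $\tilde\beta(g)^2=\int_{H_1}\beta(ug)^2du$. This function on $H_1\backslash G$ inherits the slow variation of $\beta$ under right translation by $\operatorname{supp}k$. With norms taken in $L^2(H_1\backslash G)$, \eqref{limitF} gives $\|\tilde\beta F\|\le1$ and
$$\kappa\le\|\tilde\beta\,\lambda(k)F\|\le\|\lambda(k)(\tilde\beta F)\|+\eps\|k\|_{L^1}\le\|k\|_{\Gamma_\omega}+\eps\|k\|_{L^1}.$$
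As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Realizing the points of the cone}

\subsection{Wave packets along a leaf}

\begin{proposition}\label{lower}
Let $\ell\in\Gamma_\omega$. There exist a subalgebra $\hoh$ with $\ell([\hoh,\hoh])=0$, a Lebesgue measure on $\hoh$, a sequence $t_\nu\to0^+$ and linear maps $v_\nu:C_c^\infty(G)\to C^\infty(M)$, such that for all $\theta,k\in C_c^\infty(G)$:
\begin{abc}
\item $v(\theta)$ is concentrated and $\Op_t(k)v(\theta)\equiv v(k*\theta)$.
\item $\displaystyle\|v_\nu(\theta)\|^2\to\|\theta\|_\ell^2:=\int_G\int_\hoh\theta(gu)\overline{\theta(g)}\,e^{i\ell(u)}\,du\,dg$.
\end{abc}
\end{proposition}

The Hausdorff completion of $C_c^\infty(G)$ for $\|\ \|_\ell$, with left translations, is $\Ind_{\hoh,\ell}$.

\begin{proof}
Let $a_{t_\nu}(x_\nu,\xi_\nu)\to\ell$ as in the definition of $\Gamma_\omega$. Put $\lambda=|\xi_\nu|$, so that $(x_\nu,\xi_\nu/\lambda)\to(x_0,\xi_0)$. Let $\varrho=\varrho_\nu$ satisfy $1\le\varrho\le\min(\lambda,1/t)^{1/4}$. Introduce the symplectic coordinates $Z=(y,\eta)$ given by
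$$x=x_\nu+\varrho^{-1}\lambda^{-1/2}y,\qquad\xi=\xi_\nu+\varrho\lambda^{1/2}\eta.$$
Put $b(Z)=\chi_1(x,\xi/\lambda)\,a_t(x,\xi)\in\gog^*$ and $b_g=\langle b,g\rangle$, where $\chi_1$ is a fixed cut-off with small support, equal to $1$ near $(x_0,\xi_0)$. Each derivative in $Z$ gains a factor $\varrho\lambda^{-1/2}$. So all derivatives of $b$ of order $\ge2$ are $O(t\varrho^2)$, and tend uniformly to $0$.

Below, $g$ stays in a compact set. The trajectories we use then move $(x,\xi/\lambda)$ by $O(t)$, and remain where $\chi_1=1$. In that region, the differentials in $Z$ of $\gamma$ and $h$ tend to $0$.

\emph{1. Choice of $\varrho$ and $\hoh$.} Let $L:\gog\to\R^{2n}$ be the map $Y\mapsto db_Y(0)$, with singular values $\sigma_1\ge\sigma_2\ge\cdots$. We claim that $\varrho$ can be chosen so that, along a subsequence, each $\sigma_i$ tends to $0$ or to $\infty$.

The largest $i\times i$ minor of $L$ is comparable to $\sigma_1\cdots\sigma_i$. As a function of $\varrho$, each such minor is a monomial whose exponent has the parity of $i$. So the ratio of two non-zero minors of consecutive sizes is a non-constant monomial. The set of values of $\log\varrho$ for which one of these ratios has its modulus in $[e^{-N},e^N]$ therefore has measure $O(N)$. Let $N\to\infty$ slowly and choose $\log\varrho$ outside this set. The claim follows.

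Suppose that $\sigma_1,\dots,\sigma_e\to\infty$ and that the others tend to $0$. Put $D=\sigma_1\cdots\sigma_e$. We may assume that the singular vectors converge. Let $\hoh$ be the space of limits of sequences $Y^{(\nu)}$ with $LY^{(\nu)}\to0$. For two such sequences, the value and the differential at $0$ of $\{b_{Y^{(\nu)}},b_{Y'^{(\nu)}}\}$ tend to $0$. Since $b(0)\to\ell$, equation \eqref{bracket} shows that $[\hoh,\hoh]\subset\hoh\cap\ker\ell$.

\emph{2. The packets.} Put $Z_s=\exp(-sH_{b_g})0$ and $Z(g)=Z_1$. As in the usual propagation of coherent states \cite{Hepp}, solve
$$\partial_s\phi_s=i(T_{Z_s}b_g)^\Weyl\phi_s,\qquad\phi_0=\varphi,$$
and put $\phi(g)=\phi_1$. Then $\phi_s$ is $\tau_{Z_s}\varphi$ multiplied by a phase.

Fix $Y$, write $\partial_Y$ for the derivative with respect to $g$ in the direction $Y$, and put $c_s=\int_0^sb_Y\circ\exp(s'H_{b_g})\,ds'$. We have
\begin{equation}\label{variation}
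\partial_YZ_s=-H_{c_s}(Z_s),\qquad\partial_Y\phi_s=i(T_{Z_s}c_s)^\Weyl\phi_s.
\end{equation}
The first identity is the formula for the variation of a flow. Together with $\partial_sc_s=b_Y+\{b_g,c_s\}$, it gives
$$\partial_s(T_{Z_s}c_s)=\partial_Y(T_{Z_s}b_g)+\{T_{Z_s}b_g,T_{Z_s}c_s\}.$$
So the two sides of the second identity satisfy the same linear equation in $s$, and both vanish for $s=0$.

By proposition \ref{flow}, $c_1=\langle b,hY\rangle$ near $Z(g)$, and $b(Z(g))$ is bounded. Hence freezing $h$ at $Z(g)$ changes the $1$-jet of $c_1$ at this point by $o(1)$. Define vector fields on $G$ by $V_Y(g)=h(t,g,Z(g))^{-1}Y$. They tend to $R_Y$ with all derivatives, on compact sets. From \eqref{variation} and \eqref{taylor} we get
\begin{equation}\label{intertwine}
V_YZ(g)=-H_{b_Y}(Z(g))+o(1),\qquad ib_Y^\Weyl\phi(g)=V_Y\phi(g)+\tau_{Z(g)}\rho_g,
\end{equation}
where $\rho_g\to0$ in $\cS$, uniformly on compact sets.

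\emph{3. Overlaps.} Let $u=u(g,g')$ be the image of $g'$ under the time one flow of $-V_g$. It tends to $g^{-1}g'$ in $C^1$, and $g'\mapsto u$ is a diffeomorphism onto its image. Integrate \eqref{intertwine} along this flow. The Lipschitz constant of $H_{b_g}$ tends to $0$, so
$$Z(u)=\exp(H_{b_g})Z(g')+o(1),\qquad\phi(u)\equiv\exp(-ib_g^\Weyl)\phi(g').$$
By construction, $\exp(H_{b_g})Z(g)=0$ and $\exp(-ib_g^\Weyl)\phi(g)\equiv\varphi$. The small Lipschitz constant also gives $|Z(u)|\ge|Lu|/2$. Therefore
\begin{equation}\label{gram}
|Lu|\le4|Z(g')-Z(g)|+1,\qquad\langle\phi(g'),\phi(g)\rangle=\langle\phi(u),\varphi\rangle+o(1).
\end{equation}
If $Lu$ stays bounded, then so does the trajectory defining $Z(u)$, and $\phi(u)\equiv\exp(i(T_0b_u)^\Weyl)\varphi$. In this case
\begin{equation}\label{gauss}
\langle\phi(u),\varphi\rangle=\exp\big(i\ell(u)-|Lu|^2/4\big)+o(1).
\end{equation}

Put $\tilde v(\theta)=D^{1/2}\int\theta(g)\phi(g)\,dg$. Write $\|\tilde v(\theta)\|^2$ as a double integral, replace the variable $g'$ by $u$, and rescale the first $e$ singular coordinates of $u$ by $\sigma_1,\dots,\sigma_e$. This absorbs the factor $D$. By \eqref{overlap} and \eqref{gram}, the integrand is $O((1+|Lu|)^{-d-1})$. By \eqref{gauss} and dominated convergence, $\|\tilde v(\theta)\|^2\to\|\theta\|_\ell^2$, for $(4\pi)^{e/2}$ times the Euclidean measure of $\hoh$.

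The same domination shows that $D^{1/2}\int\theta(g)\tau_{Z(g)}\rho_g\,dg\to0$. Integrating \eqref{intertwine} by parts, we obtain
\begin{equation}\label{generator}
ib_Y^\Weyl\tilde v(\theta)\equiv\tilde v(Y*\theta),
\end{equation}
uniformly for $\theta$ in a bounded set.

\emph{4. Return to $M$.} Apply the unitary which implements the change of variables $Z\mapsto(x,\xi)$, and multiply by the cut-off $\chi_0$ of the chart. Call $v_\nu(\theta)$ the image of $\tilde v(\theta)$. It is a superposition, of total mass polynomial in $\lambda$, of Gaussians whose centers tend to $(x_0,\xi_0)$ in the variables $(x,\xi/\lambda)$, and whose widths in these variables are at most $\lambda^{-1/4}$. So it is $O(\lambda^{-\infty})$ microlocally outside any neighborhood of that point. Hence it is concentrated, and $X_t(Y)$ acts on it as $ib_Y^\Weyl$ up to $O(t)+O(\lambda^{-\infty})$. Now (b) is proved, and (a) follows from \eqref{generator} and lemma \ref{integrate}.
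\end{proof}

\subsection{Necessity of the condition}

\begin{corollary}\label{necessary}
In theorem \ref{main}, b) implies a).
\end{corollary}

\begin{proof}
Let $\ell\in\Gamma_\omega\setminus\{0\}$. Apply b) to $\Op_t(k)v(\theta)$, with $k\in C_c^\infty(G)$ and $\theta\in C_c^\infty(G)^q$, and multiply by $t^m$. By propositions \ref{calculus} and \ref{lower}, the lower order terms disappear in the limit, and
$$\sum_{|\alpha|=m}\|Y^\alpha*k*\theta\|_\ell^2\le C'\|P_\omega*k*\theta\|_\ell^2.$$
For fixed $k$, this says that a certain self-adjoint matrix over $C_c^\infty(G)$ is positive in $\Ind_{\hoh,\ell}$. By (N2), it is positive in $\pi_\ell$. Letting $k$ tend to the Dirac mass, we get $\sum\|\pi_\ell(Y^\alpha)v\|^2\le C'\|\pi_\ell(P_\omega)v\|^2$ for smooth vectors $v$.

If $\pi_\ell(P_\omega)v=0$, then $\pi_\ell(Y_j)^{m/w_j}v=0$ for $j\le p$. By skew-symmetry $\pi_\ell(Y_j)v=0$. So $v$ is invariant, whence $v=0$.
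\end{proof}

\section{The parametrix}

We say that $P_\omega$ is \emph{strongly injective} on a cone $\Gamma$ if $\pi_\ell(P_\omega)$ is injective on distribution vectors for every $\ell\in\Gamma\setminus\{0\}$. We first work under this assumption, and then show that it follows from a).

Fix an integer $K\ge m+2$ and put $J=16K$. Choose $\theta\in C_c^\infty(G)$ which agrees with the Dirac mass on polynomials of weight $<2rJ$, and put $\psi=\theta-\theta_2\in\cD_J$. The sum $\sum_{|i|\le i_1}\psi^{(i)}$ telescopes. By (N3), for $\ell\ne0$ we have
\begin{equation}\label{partition}
\sum_{i\in\Z}\pi_\ell(\psi^{(i)})=1,
\end{equation}
strongly on the Hilbert space and weakly on distribution vectors. The trivial representation vanishes on $\cD_J$.

\subsection{Division on the group}

\begin{lemma}\label{division}
Assume that $P_\omega$ is strongly injective on a cone $\Gamma$, and let $\eps>0$. There is a $q\times q'$ matrix $k$ over $\cD_J$ such that $e=\psi\,1_q-k*P_\omega$ satisfies
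$$\|e*e^{(i)}\|_\Gamma\le\eps\,2^{-2K|i|}\qquad\text{for all }i\in\Z.$$
\end{lemma}

\begin{proof}
To a row $f\in\cD_J^{\,q}$ associate the infinite row $\hat f=(2^{4K|i|}f_c*\psi^{(i)})_{i\in\Z,\,c\le q}$. Its entries are norm summable by \eqref{groupao}. We regard it as an element of $C^*_\Gamma\otimes\mathcal K$ with a single non-zero row. Let $\mathcal L$ be the closure of the set of rows associated with $k*P_\omega$, $k\in\cD_J^{\,q'}$. It is a left $C^*_\Gamma$-module.

Let $f$ be a row of $\psi\,1_q$. We claim that $\hat f\in\mathcal L$. Otherwise $\hat f$ is not in the closed left ideal of $C^*_\Gamma\otimes\mathcal K$ generated by $\mathcal L$. A closed left ideal is an intersection of left kernels of pure states \cite[2.9.5]{Dixmier}. So there are $\pi=\pi_\ell$, $\ell\in\Gamma$, and a square summable family $(v_i)_{i\in\Z}$ of $q$-tuples of vectors, which is killed by $\pi(\mathcal L)$ but not by $\pi(\hat f)$. In particular $\ell\ne0$. The series
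$$v=\sum_i2^{4K|i|}\pi(\psi^{(i)})v_i$$
converges to a distribution vector: for $i\to+\infty$ because of the vanishing moments, and for $i\to-\infty$ by (N3). We have $\pi(f)v\ne0$, while $\pi(k)\pi(P_\omega)v=0$ for all $k$. By \eqref{partition}, $\pi(P_\omega)v=0$. This contradicts strong injectivity, and the claim follows.

Thus, for every $\eta'>0$, there is a matrix $k'$ such that $e'=\psi\,1_q-k'*P_\omega$ satisfies $\|e'*\psi^{(i)}\|_\Gamma\le\eta'2^{-4K|i|}$. By \eqref{partition}, $\|e'\|_\Gamma\le3\eta'$.

Put $\vartheta=\sum_{|j|\le j_1}\psi^{(j)}$ and $k=\vartheta*k'$, so that $e=(\psi-\vartheta*\psi)1_q+\vartheta*e'$. Consider the seminorm
$$N(f)=\sup_i2^{4K|i|}\max\big(\|f*\psi^{(i)}\|_\Gamma,\ \|\psi^{(i)}*f\|_\Gamma\big).$$
By \eqref{groupao}, the product of $\psi^{(j)}*\psi$ with $\psi^{(i)}$, on either side, has norm at most $C2^{-J|j|/2}2^{-J|i|/4}$. Hence $N(\psi-\vartheta*\psi)\to0$ as $j_1\to\infty$. For fixed $j_1$, we have $N(\vartheta*e')=O(\eta')$. So $\eta=N(e)$ can be made as small as we like. Finally $\|e\|_\Gamma\le3\eta$, and by \eqref{partition} and invariance under dilations,
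$$\|e*e^{(i)}\|_\Gamma\le\sum_j\|e*\psi^{(j)}*e^{(i)}\|_\Gamma\le3\eta^2\sum_j2^{-4K\max(|j|,|j-i|)}\le12\,\eta^2\,2^{-2K|i|}.$$
This proves the lemma.
\end{proof}

\subsection{Summing over the scales}

For a family $T$, we write $T[j]$ for $T_{2^{-j}}$. Put $\Theta_t=\Op_t(\theta)$ and $\Delta_t=\Op_t(\psi)$. Then $\Delta[j]=\Theta[j]-\Theta[j-1]$, and $\Theta[j]\to1$ strongly. The Neumann series below is in the spirit of Coifman's argument in \cite{DJS}.

\begin{proposition}\label{parametrix}
\begin{abc}
\item Assume that $P_\omega$ is strongly injective on $\Gamma_\omega$. There is a conic neighborhood $V$ of $\omega$ with the following property. Let $P'$ differ from $P$ by lower order terms, let $A\in\Psi^0$ with $\WF(A)\subset V$, and let $f\in L^2$ with $P'Af\in L^2$. Then, for $|\alpha|\le m$ and all large $j_1$,
\begin{equation}\label{estimate}
\|X^\alpha Af\|\le C\,2^{j_1(|\alpha|-m)}\|P'Af\|+C_{j_1}\|f\|,
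\end{equation}
where the constants do not depend on $f$, and $C$ does not depend on $j_1$. Moreover, for every word $\alpha$,
\begin{equation}\label{pieces}
\|X^\alpha\Delta[j]Af\|=O(2^{j(|\alpha|-m)}).
\end{equation}
\item Let $\pi$ be an irreducible representation of $G$, and let $\Gamma$ be a cone such that $\limsup_{t\to0}\|\pi(k_t)\|\le\|k\|_\Gamma$ for all $k\in C_c^\infty(G)$. If $P_\omega$ is strongly injective on $\Gamma$, then every distribution vector killed by $\pi(P_\omega)$ is smooth.
\end{abc}
\end{proposition}

\begin{proof}
a) Take $k,e$ from lemma \ref{division}, with $\eps=1/400$. The families
$$Q_t=\Op_t(k),\qquad E_t=\Delta_t-Q_t\,t^mP$$
are oscillating, and $E$ has symbol $e$.

\emph{1. The errors are small.} We claim that there are a cut-off $B=B_\nu$ and an integer $l_0$ such that
\begin{equation}\label{small}
\|E[l]B\,E[l']B\|\le\tfrac1{72}\,2^{-2K|l-l'|}\qquad\text{for }l,l'>l_0.
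\end{equation}
For each $B=B_\nu$, the commutator $[X_t^\alpha,B]$ is $t$ times a $t$-polynomial. So $\limsup_{t\to0}\|X_t^\alpha BE_t\|$ has a bound which does not depend on $\nu$, and so does $\limsup_{t\to0}\|X_t^\alpha B^*E_t^*\|$. By lemma \ref{ao}, the left hand side of \eqref{small} is at most $C_12^{-J|l-l'|}$ for $l,l'>l_0(\nu)$, with $C_1$ \emph{independent of} $\nu$. This gives \eqref{small} for $|l-l'|>i_0$, with $i_0$ independent of $\nu$.

Now fix $|i|\le i_0$ and put $t'=2^{-i}t$. Let $f_\nu$ be smooth unit vectors, and let $t_\nu$ tend to $0$ so fast that $[B_\nu,\Op_{t'}(e)]\to0$, which is possible by \eqref{commute}. By proposition \ref{calculus},
$$E_tB_\nu E_{t'}B_\nu f_\nu\equiv\Op_t(e*e^{(i)})B_\nu^2f_\nu.$$
Theorem \ref{upper} then shows that
$$\limsup_\nu\,\limsup_{t\to0}\|E_tB_\nu E_{t'}B_\nu\|\le4\|e*e^{(i)}\|_{\Gamma_\omega}\le\tfrac1{100}\,2^{-2K|i|}.$$
Choosing first $\nu$ and then $l_0$, we get \eqref{small}.

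Let $V$ be an open cone around $\omega$ on which $B$ equals $1$. Replacing $P$ by $P'$ changes $E_t$ by $t$ times an oscillating family. So, with the same $B$ and a larger $l_0$, \eqref{small} holds with the constant $1/36$. We write $P$ for $P'$ from now on, and put $F_l=E[l]B$. All the indices $j,l,l_1,\dots$ below are larger than $l_0$.

\emph{2. Products.} For any bounded operators, grouping the factors in pairs in two ways gives
\begin{equation}\label{cotlar}
\|S_0\cdots S_N\|^2\le\|S_0\|\,\|S_0S_1\|\,\|S_1S_2\|\cdots\|S_{N-1}S_N\|\,\|S_N\|.
\end{equation}
Let $T,T'$ be oscillating. From \eqref{small} and lemma \ref{ao} we get
$$\|T[j]F_{l_1}\cdots F_{l_N}T'[l]\|\le C\,6^{-N}\,2^{-K(|j-l_1|+|l_1-l_2|+\dots+|l_N-l|)}.$$
Since $\sum_i2^{-|i|}=3$, it follows that
\begin{equation}\label{chain}
\sum_{l_1,\dots,l_N}\|T[j]F_{l_1}\cdots F_{l_N}T'[l]\|\le C\,2^{-N}\,2^{-(K-1)|j-l|}.
\end{equation}
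By lemma \ref{ao} again, the same bound holds with $l=l_0$ if $T'[l]$ is replaced by a fixed operator $S$ such that every $X^\alpha S$ is bounded.

\emph{3. Iteration.} Put $v=Af$ and $v'=PBv$. Note that $v'-PAf$ is a smoothing operator applied to $f$. From $Bv=\Theta[l_0]Bv+\sum_l\Delta[l]Bv$ we get
\begin{equation}\label{identity}
v=\sum_lF_lv+\sum_l2^{-lm}Q[l]v'+Sf,\qquad S=(1-B+\Theta[l_0]B)A.
\end{equation}
Every $X^\alpha S$ is bounded. Apply $T[j]$ to \eqref{identity}, and substitute \eqref{identity} repeatedly in the first sum. By \eqref{chain}, all the series converge absolutely, and the remainder $\sum T[j]F_{l_1}\cdots F_{l_N}v$ tends to $0$ as $N\to\infty$. Thus
\begin{equation}\label{expansion}
T[j]v=\sum_l2^{-lm}W_{j,l}\,v'+O(2^{-(K-1)j}\|f\|),
\end{equation}
where
$$W_{j,l}=\sum_{N\ge0}\ \sum_{l_1,\dots,l_N}T[j]F_{l_1}\cdots F_{l_N}Q[l],\qquad\|W_{j,l}\|\le C\,2^{-(K-1)|j-l|}.$$
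Take $T_t=X_t^\alpha\Delta_t$. Since $K-1>m$, this proves \eqref{pieces}.

\emph{4. Summation.} Fix $i$, and put $W_j=W_{j,j-i}$. Expand $W_j^*W_{j'}$ and $W_jW_{j'}^*$, and apply \eqref{cotlar} to each product. The two middle factors are oscillating, at scales which differ by $|j-j'|$. Hence
$$\|W_j^*W_{j'}\|+\|W_jW_{j'}^*\|\le C\,2^{-2(K-1)|i|}\,2^{-K|j-j'|}.$$
By the Cotlar--Stein lemma, $\|\sum_jc_jW_j\|\le C2^{-(K-1)|i|}\sup|c_j|$ for any bounded sequence of scalars. Now, in the sense of distributions,
$$X^\alpha v=X^\alpha\Theta[j_1]v+\sum_{j>j_1}2^{j|\alpha|}T[j]v.$$
Insert \eqref{expansion}, write $2^{j|\alpha|-lm}=2^{im}\,2^{j(|\alpha|-m)}$ with $i=j-l$, and sum first over $j$ and then over $i$. This gives \eqref{estimate}.

\medskip
b) We repeat steps 1--3 in the Hilbert space of $\pi$, with $X_i=\pi(Y_i)$, $P=\pi(P_\omega)$, scalars in place of $\Psi^0$, and $A=B=1$. Here $\Op_t(k)=\pi(k_t)$, so products and derivatives of these operators are given exactly by convolution. Lemma \ref{ao} holds with the same proof. Inequality \eqref{small} follows from lemma \ref{ao} for $|l-l'|>i_0$, and from lemma \ref{division} and the assumption on $\Gamma$ for $|l-l'|\le i_0$.

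Let $v=\sum_{|\beta|\le N_0}X^\beta v_\beta$ satisfy $Pv=0$, and take $K>N_0+1$. Then \eqref{identity} reads $v=\sum F_lv+\Theta[l_0]v$, and $\Theta[l_0]v$ is a smooth vector. Each $F_lX^\beta$ equals $2^{l|\beta|}T'[l]$ with $T'$ oscillating. So \eqref{chain} still shows that the series converge and that the remainder tends to $0$. We obtain
$$\|X^\alpha\Delta[j]v\|=O(2^{j(|\alpha|-K+1)}).$$
Hence $X^\alpha v$ lies in the Hilbert space for $|\alpha|<K-1$. Since $K$ can be taken arbitrarily large, $v$ is smooth.
\end{proof}

\subsection{Smooth vectors and distribution vectors}

The next fact concerns only the group $G$, and it is known in substance (see \cite{N2,Hebisch} and the abstract theorem used in \cite{Mohsen2}). We include a proof, since it is now short.

\begin{proposition}\label{strong}
Let $\Gamma$ be a cone. If $\pi_\ell(P_\omega)$ is injective on smooth vectors for all $\ell\in\Gamma\setminus\{0\}$, then $P_\omega$ is strongly injective on $\Gamma$.
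\end{proposition}

\begin{proof}
Let $\ell\in\Gamma\setminus\{0\}$ have coadjoint orbit $O$. The set $\Sigma(\ell)=\bigcup_{t>0}\delta_tO$ is semi-algebraic. We argue by induction on its dimension. Put
$$\Gamma'=\bigcap_{s>0}\ \overline{\bigcup_{t\le s}\delta_tO}.$$
This is a cone contained in $\Gamma$, and $\limsup_{t\to0}\|\pi_\ell(k_t)\|\le\|k\|_{\Gamma'}$ by (N1).

With $\gog_j$ as in (N3), the elements of $\Gamma'$ vanish on $\gog_j$, and those of $\Sigma(\ell)$ do not. So $\Gamma'$ is contained in $\overline{\Sigma(\ell)}\setminus\Sigma(\ell)$, a semi-algebraic set of smaller dimension. Since $\Sigma(\ell')\subset\Gamma'$ for $\ell'\in\Gamma'$, the induction hypothesis shows that $P_\omega$ is strongly injective on $\Gamma'$. By proposition \ref{parametrix}.b), the kernel of $\pi_\ell(P_\omega)$ consists of smooth vectors. It is therefore zero.
\end{proof}

\subsection{Proof of the main theorem}

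Corollary \ref{necessary} shows that b) implies a).

Assume a). By proposition \ref{strong}, proposition \ref{parametrix}.a) applies. Take $A$ elliptic at $\omega$ with $\WF(A)\subset V$. Since $[P,A]$ and $[X^\alpha,A]$ are lower order terms, \eqref{estimate} gives b).

Assume now H\"ormander's condition as well. Shrink $V$ so that one of the $X_i$, $i\le d$, is elliptic on $V$. Let $f$ be a distribution such that $Pf$ is in $H^s$ on an open cone $V'\subset V$. Say that $(\mathrm H_\varsigma)$ holds if $X^\alpha f$ is in $H^\varsigma$ on $V'$ for all $|\alpha|<m$. This is true for some $\varsigma$.

Suppose that $(\mathrm H_\varsigma)$ holds, with $\varsigma\le s$. Let $\Lambda$ be an invertible scalar elliptic classical operator of order $\varsigma$. Then $P'=\Lambda P\Lambda^{-1}$ differs from $P$ by lower order terms. Let $A,A_1\in\Psi^0$ have their wave front sets in $V'$, with $A_1$ equal to $1$ near $\WF(A)$, and put $f'=\Lambda A_1f\in L^2$. We have
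$$P'Af'=AP'f'+[P',A]f'\in L^2.$$
By \eqref{estimate}, and since $A$ is arbitrary, $X^\alpha f$ is in $H^\varsigma$ on $V'$ for $|\alpha|\le m$.

For $|\alpha|<m$, put $v_j=X^\alpha\Delta[j]Af'$. By \eqref{pieces}, $\|v_j\|=O(2^{-j})$ and $\|X_iv_j\|=O(2^{j(r-1)})$. By ellipticity of $X_i$ and interpolation, $v_j$ is $O(2^{-j/2})$ in $H^{1/(2r)}$, microlocally on $V$. The remaining term $X^\alpha\Theta[l_0]Af'$ is microlocally smooth on $V$. Hence $(\mathrm H_{\varsigma+1/(2r)})$ holds.

After finitely many steps we reach $\varsigma=s$, which proves c). Since $V$ does not depend on $s$, we also get $\WF(f)\cap V=\WF(Pf)\cap V$.

Finally, assume c). The Banach space $\{f\in L^2;\ Pf\in L^2\}$ is the union, over $\nu$ and $N$, of the closed convex symmetric sets defined by $\sum_{|\alpha|=m}\|B_\nu X^\alpha f\|\le N$. By Baire's theorem, one of them is a neighborhood of $0$. This is b), with $A=B_\nu$. \hfill$\square$

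\section{Consequences}

\subsection{The global estimate}

\begin{corollary}\label{global}
Assume that the $X_j$ generate a foliation at every point of $S^*M$. The inequality
$$\sum_{|\alpha|\le m}\|X^\alpha f\|\le C\big(\|Pf\|+\|f\|\big)\qquad(f\text{ smooth})$$
holds if and only if condition a) of theorem \ref{main} holds at every point of $S^*M$.
\end{corollary}

\begin{proof}
The inequality implies b) everywhere. Conversely, take a finite partition $1=\sum A_i$ subordinate to the neighborhoods $V$ of proposition \ref{parametrix}. We take these so small that the cut-offs $A_0$ equal $1$ on them. Put $N(f)=\sum_{|\alpha|<m}\|X^\alpha f\|$, so that $\|PA_if\|\le C(\|Pf\|+N(f))$. With $j_1$ large, \eqref{estimate} gives $N(f)\le\frac12(\|Pf\|+N(f))+C\|f\|$. This bounds $N(f)$. Now apply \eqref{estimate} with $|\alpha|=m$.
\end{proof}

\subsection{Singular foliations and powers of symbols}

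\begin{remark}
By examples \ref{exa}, corollary \ref{global} applies to any family of vector fields whose brackets span a singular foliation $\cF$, whatever the dimensions of the leaves. It applies in particular to all real analytic vector fields. Suppose that the $X_j$ have weight $1$ and already span $\cF$. Then $r=1$, the group $G$ is abelian, and the cones together form the closure of the image of $T^*M$ in the cotangent space $\cF^*$ of \cite{AS1}. Condition a) is then ellipticity on this closure (compare \cite{Mohsen1}).
\end{remark}

\begin{example}
Let $D_1,\dots,D_p\in\Psi^1$ have real symbols $a_j$, and assume that the $X_j=iD_j$ generate a foliation everywhere. Let $m_j\ge1$ be integers, with $a_j\ge0$ whenever $m_j$ is odd. If $\operatorname{Re}c_j>0$ for all $j$, then
$$\sum_j\|D_j^{m_j}f\|\le C\Big(\Big\|\sum_jc_jD_j^{m_j}f\Big\|+\|f\|\Big).$$
Indeed, take $m=\prod m_j$ and $w_j=m/m_j$. If $a_j\ge0$, then $\ell(Y_j)\ge0$ on each cone. By Kirillov's description of restrictions to subgroups, $-i\pi_\ell(Y_j)\ge0$ for $\ell\in\Gamma_\omega$. So all the operators $(-i\pi_\ell(Y_j))^{m_j}$ are non-negative. If $\pi_\ell(P_\omega)v=0$, the real part of $\langle\pi_\ell(P_\omega)v,v\rangle$ shows that each of them kills $v$. Hence $v$ is invariant, and $v=0$ when $\ell\ne0$. When some $m_j$ is odd, $P_\omega$ need not be injective in all the non-trivial representations of $G$, so the restriction to the cone is essential.
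\end{example}

\begin{thebibliography}{99}\small

\bibitem{AMY} I. Androulidakis, O. Mohsen and R. Yuncken, A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture. arXiv:2201.12060.

\bibitem{AS1} I. Androulidakis and G. Skandalis, The holonomy groupoid of a singular foliation. \emph{J. Reine Angew. Math.} 626 (2009), 1--37.

\bibitem{AS2} I. Androulidakis and G. Skandalis, Pseudodifferential calculus on a singular foliation. \emph{J. Noncommut. Geom.} 5 (2011), 125--152.

\bibitem{Brown} I. D. Brown, Dual topology of a nilpotent Lie group. \emph{Ann. Sci. \'Ecole Norm. Sup.} 6 (1973), 407--411.

\bibitem{CGGP} M. Christ, D. Geller, P. G{\l}owacki and L. Polin, Pseudodifferential operators on groups with dilations. \emph{Duke Math. J.} 68 (1992), 31--65.

\bibitem{CF} A. C\'ordoba and C. Fefferman, Wave packets and Fourier integral operators. \emph{Comm. Partial Differential Equations} 3 (1978), 979--1005.

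\bibitem{CGG} L. Corwin, F. P. Greenleaf and G. Gr\'elaud, Direct integral decompositions and multiplicities for induced representations of nilpotent Lie groups. \emph{Trans. Amer. Math. Soc.} 304 (1987), 549--583.

\bibitem{DJS} G. David, J.-L. Journ\'e and S. Semmes, Op\'erateurs de Calder\'on--Zygmund, fonctions para-accr\'etives et interpolation. \emph{Rev. Mat. Iberoamericana} 1 (1985), no.~4, 1--56.

\bibitem{Debord} C. Debord, Hypoellipticit\'e de polyn\^omes de champs de vecteurs et conjectures de Helffer et Nourrigat. arXiv:2504.13508.

\bibitem{DS} C. Debord and G. Skandalis, Adiabatic groupoid, crossed product by $\R_+^*$ and pseudodifferential calculus. \emph{Adv. Math.} 257 (2014), 66--91.

\bibitem{Dixmier} J. Dixmier, \emph{$C^*$-algebras}. North-Holland, 1977.

\bibitem{Egorov} Yu. V. Egorov, Subelliptic operators. \emph{Russian Math. Surveys} 30 (1975), no.~2, 59--118.

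\bibitem{Hebisch} W. Hebisch, On operators satisfying the Rockland condition. \emph{Studia Math.} 131 (1998), 63--71.

\bibitem{HN1} B. Helffer and J. Nourrigat, Caract\'erisation des op\'erateurs hypoelliptiques homog\`enes invariants \`a gauche sur un groupe de Lie nilpotent gradu\'e. \emph{Comm. Partial Differential Equations} 4 (1979), 899--958.

\bibitem{HN2} B. Helffer and J. Nourrigat, \emph{Hypoellipticit\'e maximale pour des op\'erateurs polyn\^omes de champs de vecteurs}. Progress in Mathematics 58, Birkh\"auser, 1985.

\bibitem{Hepp} K. Hepp, The classical limit for quantum mechanical correlation functions. \emph{Comm. Math. Phys.} 35 (1974), 265--277.

\bibitem{Hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators III, IV}. Springer, 1985.

\bibitem{Kirillov} A. A. Kirillov, Unitary representations of nilpotent Lie groups. \emph{Russian Math. Surveys} 17 (1962), no.~4, 53--104.

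\bibitem{Mohsen1} O. Mohsen, Blow-up groupoid of singular foliations. Preprint, 2021.

\bibitem{Mohsen2} O. Mohsen, Microlocal maximal hypoellipticity from the geometric viewpoint: I. arXiv:2601.22122.

\bibitem{N1} J. Nourrigat, R\'eduction microlocale des syst\`emes d'op\'erateurs pseudo-diff\'erentiels. \emph{Ann. Inst. Fourier} 36 (1986), no.~3, 83--108.

\bibitem{N2} J. Nourrigat, In\'egalit\'es $L^2$ et repr\'esentations de groupes nilpotents. \emph{J. Funct. Anal.} 74 (1987), 300--327.

\bibitem{N3} J. Nourrigat, Subelliptic systems. \emph{Comm. Partial Differential Equations} 15 (1990), 341--405; Syst\`emes sous-elliptiques II. \emph{Invent. Math.} 104 (1991), 377--400.

\bibitem{RS} L. P. Rothschild and E. M. Stein, Hypoelliptic differential operators and nilpotent groups. \emph{Acta Math.} 137 (1976), 247--320.

\bibitem{Tataru} D. Tataru, Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation. \emph{Amer. J. Math.} 122 (2000), 349--376.

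\end{thebibliography}

\end{document}
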